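\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CPb}{\overline{\CC\PP}{}^2}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\re}{Re}

\title{Reduced curve counts and the symplectic cone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a symplectic four-manifold with $b^+>1$, the counts of moving curves vanish. We show that such curves can still obstruct symplectic forms. For $b^+=2$ we use the canonical curve to extract a reduced count, and deduce an inequality between the Gromov width and the Gromov norm of the symplectic class. As an application, we find two deformation equivalent symplectic forms whose average class has positive square and contains no symplectic form.
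\end{abstract}
\maketitle

\section{Introduction}

Holomorphic curves are the main source of restrictions on the cohomology class of a symplectic form. A class with a non-zero Gromov-Witten (GW) invariant has positive area, and this gives a linear inequality on the symplectic class. For four-manifolds with $b^+=1$ such classes are abundant, and Li and Liu used them to determine the symplectic cone \cite{LL2}.

For $b^+>1$ almost all of these invariants are zero. On a K\"ahler surface, a holomorphic two-form confines the GW-invariants to its zero divisor. This was found by Lee and Parker \cite{LP}, and Kiem and Li explained it by a cosection of the obstruction sheaf \cite{KL}. The symplectic counterpart is Taubes's theorem that only rigid curves contribute to the Seiberg-Witten (SW) invariants \cite{T2}.

This vanishing suggests that a symplectic class is restricted only by its volume and by the few linear inequalities that survive. For minimal K\"ahler surfaces with $p_g>0$, this is a conjecture of T.-J. Li \cite{Li2}. Evidence for it and for its analogue on blow-ups is in \cite{LU,LMS,EV}; see \cite{LN} for recent work on forms taming complex structures. For products $S^1\times M^3$, Friedl and Vidussi determined the cone from the SW-invariants of finite covers \cite{FV}, and the inequalities are again linear. We show that the expectation is false in general.

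\begin{theo}[A non-linear obstruction]\label{main}
There is a closed four-manifold $Z$ with deformation equivalent symplectic forms $\Omega_+$ and $\Omega_-$ such that the class $\frac12([\Omega_+]+[\Omega_-])$ has positive square and contains no symplectic form. The classes obtained in this way include a non-empty open subset of $H^2(Z,\RR)$.
\end{theo}

Such an average satisfies every linear inequality that holds throughout the deformation class. In particular, it satisfies the inequalities imposed by the GW- and SW-invariants of $Z$ and of all its finite covers. The theorem excludes symplectic forms of every deformation class. We know of no earlier obstruction of this kind.

The obstruction is a general inequality, in which $\|\cdot\|$ denotes the Gromov norm.

\begin{theo}[Width inequality]\label{width}
Let $(X,\omega)$ be a closed minimal symplectic four-manifold with $b^+=2$, whose canonical class $K$ has $k=K^2>0$. Put
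$$\alpha=[\omega],\qquad \alpha^\perp=\alpha-\frac{K\cdot\alpha}{k}\,K .$$
Suppose $X$ contains $k$ disjoint closed symplectic balls, of capacities $c_1,\dots,c_k$, with $\sum c_i>K\cdot\alpha$. Then $(\alpha^\perp)^2>0$ and
\begin{equation}\label{ineq}
\Bigl(\sum c_i-K\cdot\alpha\Bigr)\,\|\alpha^\perp\|\le 12\,k\,(\alpha^\perp)^2 .
\end{equation}
\end{theo}

By adding small balls, one gets the same statement for a single ball. The volume bounds its capacity by $\sqrt{\alpha^2}$. When $\alpha$ is near a null class of $K^\perp$ with non-zero Gromov norm, the bound \eqref{ineq} is of the order $K\cdot\alpha+\alpha^2$, which can be far smaller.

The proof of Theorem \ref{width} has two steps. The first produces curves in classes whose invariants vanish. On K\"ahler surfaces, reduced counts are obtained by varying the almost complex structure in the $b^+-1$ directions given by the holomorphic two-forms \cite{BL,Lee}. For $b^+=2$ one parameter is enough, provided that no curves occur at the ends of the path. We work on a blow-up of $X$. At one end the given balls exclude the curves. At the other end we use the canonical curve, on which the ordinary invariants are concentrated. The count along the path is non-zero by wall crossing. Wall crossing in families is due to Li and Liu \cite{LL1}, and its use for families of symplectic forms goes back to Kronheimer \cite{Kr}.

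In the second step we take the classes of these curves to infinity along a null ray. Their genus then grows only linearly, which bounds the Gromov norm.

The manifold $Z$ of Theorem \ref{main} comes from a K\"ahler surface with $p_g=1$, by one Luttinger surgery and one blow-up. The forms $\Omega_\pm$ are built from the holomorphic two-form. Since $b^+(Z)=2$, this manifold is not K\"ahler, and \emph{we do not settle Li's conjecture itself}. For K\"ahler surfaces we obtain an obstruction relative to a Lagrangian torus (Corollary \ref{kahler}).

Section 2 treats curves along a path of symplectic forms, and Section 3 contains the proof of Theorem \ref{width}. The example is constructed in Section 4. Theorem \ref{main} is proved in Section 5, and Section 6 returns to K\"ahler surfaces.

\smallskip
\noindent{\bf Notation}: We identify $H^2$ with $H_2$ on closed oriented four-manifolds; coefficients are real unless we say otherwise. A ball of radius $r$ has capacity $\pi r^2$. The Gromov norm is the $\ell^1$-seminorm on homology. It does not increase under continuous maps, it is preserved by maps that induce an isomorphism on $\pi_1$, and the fundamental class of a surface of genus $g\ge1$ has norm $4g-4$ \cite{Gr}.

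We use the following facts about a closed symplectic four-manifold with $b^+>1$.
\begin{enumerate}
\item[(F1)] The class $K$ is an SW basic class, and $|e\cdot[\omega]|\le K\cdot[\omega]$ for every basic class $e$ \cite{T1}.
\item[(F2)] The class $K$ is represented by an embedded, possibly disconnected, symplectic surface \cite{T2}.
\item[(F3)] Call a class \emph{exceptional} if it contains an embedded symplectic sphere of square $-1$. The set of these classes is deformation invariant. On a blow-up of a minimal manifold it consists of the classes of the exceptional spheres \cite{Mc}. The class of a smoothly embedded sphere of square $-1$ is exceptional up to sign \cite{Li1}.
\item[(F4)] The basic classes of $X\#\CPb$ restrict to basic classes of $X$, and $e\pm E$ is basic whenever $e$ is basic for $X$ \cite{FS}.
\end{enumerate}

\section{Reduced counts along a path of symplectic forms}

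In this section, $Z$ is a closed four-manifold with $b^+=2$, and $\Omega_t$, $t\in[0,1]$, is a smooth path of symplectic forms with canonical class $K_Z$. We fix a smooth path $J_t$ of compatible almost complex structures, with metrics $g_t$. In intersection numbers we write $\Omega_t$ for $[\Omega_t]$.

Let $b\in H^2(Z)$ satisfy
\begin{equation}\label{ends}
b^2\ge0,\qquad b\cdot\Omega_0<0,\qquad b\cdot\Omega_1<0 .
\end{equation}
We pick a continuous family of positive definite planes $P_t\subset H^2(Z)$, with orthogonal projections $\pi_t$. On the rectangle $\Pi=[0,1]\times[0,R]$ we consider
\begin{equation}\label{loop}
(t,r)\longmapsto\pi_t(r\Omega_t-b)\in P_t .
\end{equation}
For large $R$, this has no zero on $\partial\Pi$. On the sides $r=0$ and $r=R$, the reason is that $\pi_tb$ and $\pi_t\Omega_t$ are non-zero. If $\pi_t(r\Omega_t)=\pi_tb$ with $r>0$, the Cauchy-Schwarz inequality in the negative definite space $P_t^\perp$ gives $b\cdot\Omega_t\ge0$; so $t\ne0,1$. The space of positive planes is contractible. Hence the winding number of \eqref{loop} along $\partial\Pi$ is, up to sign, independent of $P_t$ and of $R\gg0$.

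\begin{defi}
The path $\Omega_t$ winds around $b$ if \eqref{ends} holds and this winding number is non-zero.
\end{defi}

A class $\beta\in H^2(Z,\ZZ)$ determines a $\mathrm{Spin}^c$ structure with $c_1=2\beta-K_Z$. Its Dirac operator has complex index
\begin{equation}\label{index}
\ind(\beta)=\frac{\beta^2-K_Z\cdot\beta}{2}+\frac{K_Z^2-\sigma(Z)}{8}.
\end{equation}
A \emph{$J$-holomorphic cycle} is a finite sum of irreducible $J$-holomorphic curves with positive integer coefficients.

\begin{prop}\label{curves}
Suppose $\Omega_t$ winds around $b$. Let $\beta_N$ be integral classes with $\beta_N/N\to b$ and $\ind(\beta_N)\ge1$. Then for every large $N$ there is a $t$ such that $\beta_N$ is represented by a $J_t$-holomorphic cycle.
\end{prop}

We use the SW-equations with Taubes's perturbation. For a connection $A$ on the determinant line, put $f=iF_A$, so that $[f]=2\pi c_1$. At $(t,r)\in\Pi$ the equations are
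\begin{equation}\label{SW}
D_A\psi=0,\qquad f^++q(\psi)=\eta_{t,r}:=iF^+_{A_t}+r\Omega_t .
\end{equation}
Here $A_t$ is the canonical connection on $K_Z^{-1}$, and $q(\psi)$ is the usual real self-dual form, whose length is a constant multiple of $|\psi|^2$.

We need Taubes's compactness theorem \cite[Theorem 1.3]{T2}: \emph{if $\beta\ne0$ and \eqref{SW} has solutions at $(t_n,r_n)$ with $t_n\to t$ and $r_n\to\infty$, then $\beta$ is represented by a $J_t$-holomorphic cycle.} It is stated there for constant $t_n$. Its estimates depend only on the area of $\beta$ and on bounds for the geometry, so they apply to a convergent sequence $(\Omega_{t_n},J_{t_n})$.

\begin{lemm}\label{apriori}
There is a constant $C$, independent of $\beta$, $t$ and $r$, such that every solution of \eqref{SW} satisfies
$$\|f^+\|_{L^2}^2-2\pi r\,c_1\cdot\Omega_t\le C\,\bigl(1+r+\|f^+\|_{L^2}\bigr).$$
\end{lemm}

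\begin{proof}
Let $s$ be the scalar curvature. By the Weitzenb\"ock formula, the integral $\int(|\nabla_A\psi|^2+\frac s4|\psi|^2)$ is a fixed positive multiple of $\langle f^+,q(\psi)\rangle_{L^2}$. Therefore
$$-\langle f^+,q(\psi)\rangle_{L^2}\le C_1\int|\psi|^2\le C_2\|q(\psi)\|_{L^2}.$$
We substitute $q(\psi)=\eta_{t,r}-f^+$, and use $\langle f^+,\Omega_t\rangle_{L^2}=2\pi c_1\cdot\Omega_t$.
\end{proof}

Let $H_t^+$ be the plane of $g_t$-self-dual harmonic forms. We let $w(t,r)\in H^+_t$ be the harmonic part of $\eta_{t,r}-f^+$, which does not depend on $A$. It vanishes exactly when \eqref{SW} has a solution with $\psi=0$. The next lemma is the part of the wall crossing formula of \cite{LL1} that we need.

\begin{lemm}\label{degree}
Suppose $\ind(\beta)\ge1$, and suppose \eqref{SW} has no solution over $\partial\Pi$. Then $w$ has winding number zero along $\partial\Pi$.
\end{lemm}

\begin{proof}
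We fix a connection $A^0$ and restrict to $A=A^0+ia$ with $a$ coexact. The equations define a family over $\Pi$ of $S^1$-equivariant maps in $(a,\psi)$. On the usual Sobolev spaces, each is the sum of the Fredholm operator $(-d^+,D_{A^0})$ and a compact map, and the zeros are uniformly bounded \cite{BF}. So for a large ball $\mathcal B$ there is no zero on $\partial(\Pi\times\mathcal B)$.

Finite dimensional approximation, as in \cite{BF}, now gives an $S^1$-map of spheres
$$S\bigl(\RR^{m+2}\oplus\CC^{n+\ind(\beta)}\bigr)\longrightarrow S\bigl(\RR^{m+2}\oplus\CC^{n}\bigr).$$
The two extra real dimensions come from $\Pi$ on the left and from $H_t^+$ on the right. Since $d^+$ maps the coexact forms isomorphically onto the complement of $H^+_t$, the degree $d$ on the fixed spheres is the winding number of $w$, up to sign. We suspend the map, pull back the equivariant Thom class and restrict to the fixed locus. This shows that $d\,u^n$ is divisible by $u^{n+\ind(\beta)}$ in $H^*(BS^1,\ZZ)=\ZZ[u]$. Hence $d=0$.
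\end{proof}

\begin{proof}[Proof of Proposition \ref{curves}]
We take $P_t=H^+_t$ and $\beta=\beta_N$. As $\pi_tb\ne0$ for all $t$, there is an $\epsilon>0$ such that, for large $N$, every connection satisfies $\|f^+\|_{L^2}\ge\epsilon N$ for all $t$. By \eqref{ends}, we may also assume $-2\pi c_1\cdot\Omega_t\ge\epsilon N$ for $t=0,1$.

On the three sides $r=0$, $t=0$ and $t=1$ of $\Pi$, the left hand side in Lemma \ref{apriori} is then at least $\epsilon N(\|f^+\|_{L^2}+r)$. So for large $N$ there is no solution over these sides, whatever $R$ is.

Uniformly in $(t,r)$ we have
$$w(t,r)=\pi_t(r\Omega_t-4\pi Nb)+o(N).$$
On the three sides the first term has length at least $4\pi N|\pi_tb|$, by \eqref{ends}. The same holds on the side $r=R$ when $R\gg N$. Thus $w$ has the winding number of \eqref{loop}, which is non-zero. By Lemma \ref{degree}, there is a solution on the side $r=R$. We keep $N$ fixed, let $R\to\infty$, and apply the compactness theorem.
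\end{proof}

\section{The width inequality}

We keep the notation of Theorem \ref{width}, and abbreviate
$$a=K\cdot\alpha,\qquad s=\sum c_i,\qquad V=(\alpha^\perp)^2=\alpha^2-a^2/k .$$
By (F2) and the hypothesis, $s>a>0$. Comparing volumes gives $\sum c_i^2<\alpha^2$. Since $s^2\le k\sum c_i^2$, we obtain
\begin{equation}\label{vol}
(s-a)(s+a)<kV .
\end{equation}
In particular $V>0$, so $\alpha$ and $K$ span a positive definite plane.

We let $Z$ be the blow-up of $X$ at $k+1$ points, with exceptional classes $E_0,\dots,E_k$. Then $K_Z=K+\sum_{i=0}^kE_i$. The class $E_0$ will serve only to adjust the index \eqref{index}.

\begin{lemm}\label{path}
For small $\epsilon>0$ and any $\tau_1>0$, there is a path of symplectic forms $\Omega_t$ on $Z$ with
$$[\Omega_0]=\alpha-\sum_{i=1}^kc_iE_i-\epsilon E_0,\qquad
[\Omega_1]=\alpha-\epsilon\sum_{i=0}^kE_i+\tau_1\Bigl(K-\sum_{i=1}^kE_i\Bigr).$$
The $H^2(X)$-component of $[\Omega_t]$ is $\alpha+\tau(t)K$, where $\tau$ is non-decreasing from $0$ to $\tau_1$. Moreover, $\|K\|\le4k$.
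\end{lemm}

\begin{proof}
Let $C=\coprod C_j$ be the canonical curve of (F2). As $K\cdot C_j=C_j^2$, the genus of $C_j$ is $C_j^2+1$. Since $X$ is minimal, $C_j^2\ge0$. We have $\sum C_j^2=k$, and hence $\|K\|\le4k$.

We mark $C_j^2$ points on each $C_j$. After moving $C$ by a Hamiltonian isotopy, we may assume that the $k$ marked points are the centers of the balls, and that $C$ is a complex line near each center. We add one ball of capacity $\epsilon$, disjoint from $C$ and from the other balls. Blowing up all $k+1$ balls gives $\Omega_0$.

The first half of the path shrinks the capacities $c_i$ to $\epsilon$. At its end, the proper transform $\tilde C$ of $C$ is a symplectic surface in the class $K-\sum_{i\ge1}E_i$, and each of its components has square zero. So $\tilde C$ has a symplectic product neighborhood $\tilde C\times D^2$. The second half of the path is inflation \cite{LM}: we add $\tau$ times the pull-back of a non-negative compactly supported two-form on $D^2$ of integral one, for $0\le\tau\le\tau_1$.
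\end{proof}

We next choose the null class. We put $x=(s-a)/V$. By \eqref{vol},
$$0<x<\frac{k}{s+a},\qquad \frac{x^2V}{k}<\frac{s-a}{s+a}.$$
We define $y\in(0,1)$ by $y^2=1-x^2V/k$, and set
\begin{equation}\label{null}
b=x\alpha^\perp+yK-\sum_{i=1}^kE_i .
\end{equation}

\begin{lemm}\label{winds}
We have $b^2=0$. For large $\tau_1$, the path of Lemma \ref{path} winds around $b$.
\end{lemm}

\begin{proof}
First, $b^2=x^2V+y^2k-k=0$. Next,
$$b\cdot\Omega_0=xV+ya-s=(y-1)a<0,\qquad b\cdot\Bigl(K-\sum_{i\ge1}E_i\Bigr)=(y-1)k<0 .$$
So \eqref{ends} holds for large $\tau_1$.

To find the winding number, we take every $P_t$ to be the plane spanned by $\alpha$ and $K$. The map \eqref{loop} becomes
$$(t,r)\longmapsto r\bigl(\alpha+\tau(t)K\bigr)-x(\alpha+\tau_*K),\qquad \tau_*=\frac yx-\frac ak .$$
Since $y>y^2>2a/(s+a)>xa/k$, we have $\tau_*>0$. The winding number is therefore $\pm1$ once $\tau_1>\tau_*$.
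\end{proof}

We fix such a $\tau_1$, and choose a generic path $J_t$ of compatible almost complex structures.

\begin{lemm}\label{genus}
Suppose $\beta=\beta_X-\sum_{i=0}^km_iE_i$, with $\beta_X\in H^2(X,\ZZ)$ and all $m_i\ge0$, is represented by a $J_t$-holomorphic cycle. Then
$$\|\beta_X\|\le2(\beta^2+K_Z\cdot\beta).$$
\end{lemm}

\begin{proof}
Let the cycle be $\sum n_j\Gamma_j$, with distinct $\Gamma_j$ of geometric genus $g_j$. Along a generic path, simple curves of genus $g$ and class $\Gamma$ form a manifold of dimension $2(g-1-K_Z\cdot\Gamma)+1$. This and the adjunction inequality \cite{MS} give
$$K_Z\cdot\Gamma_j\le g_j-1,\qquad 2g_j-2\le\Gamma_j^2+K_Z\cdot\Gamma_j .$$

If $\Gamma_j^2<0$, these force $\Gamma_j$ to be an embedded sphere of square $-1$. By (F3), its class is one of the $E_i$. Now suppose $\Gamma_j^2\ge0$. By (F1) and the compactness theorem, $K_Z$ is represented by a $J_t$-holomorphic cycle. Positivity of intersections gives $K_Z\cdot\Gamma_j\ge0$, so $g_j\ge1$.

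Let $D=\sum'n_j\Gamma_j$ be the sum over the components of non-negative square. Then $D=\beta_X-\sum m_i'E_i$ with $m_i'\ge m_i$. Pushing forward to $X$, and using positivity of intersections again, we get
$$\|\beta_X\|\le{\sum}'n_j(4g_j-4)\le2{\sum}'n_j(\Gamma_j^2+K_Z\cdot\Gamma_j)\le2(D^2+K_Z\cdot D).$$
Finally, $D^2+K_Z\cdot D=\beta_X^2+K\cdot\beta_X-\sum m_i'(m_i'-1)\le\be\beta^2+K_Z\cdot\beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{width}]
We choose integral classes
$$\gamma_N=Nb+\sqrt N\,\alpha+O(1)$$
orthogonal to $E_0$. Since $b^2=0$ and $b\cdot\alpha>0$, the index $\ind(\gamma_N)$ grows like $N^{3/2}$. We have
$$\ind(\gamma_N-mE_0)=\ind(\gamma_N)-\tfrac12m(m+1).$$
Let $m\ge0$ be the largest integer for which this is at least $1$, and put $\beta_N=\gamma_N-mE_0$. Then $m=O(N^{3/4})$ and $1\le\ind(\beta_N)\le m+1$. Thus
$$\beta_N/N\to b,\qquad \beta_N^2=K_Z\cdot\beta_N+o(N).$$

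By Lemma \ref{winds} and Proposition \ref{curves}, Lemma \ref{genus} applies to $\beta_N$ for large $N$. Dividing by $N$ and passing to the limit,
$$\|x\alpha^\perp+yK\|\le4K_Z\cdot b=4k(y+1).$$
As $\|K\|\le4k$, we conclude that $x\|\alpha^\perp\|\le4k(2y+1)\le12k$. This is \eqref{ineq}.
\end{proof}

\section{Symplectic forms from a holomorphic two-form}

We now construct a manifold to which Theorem \ref{width} applies, and on which the only linear constraint is $K\cdot\alpha>0$.

\begin{prop}\label{example}
There is a closed minimal symplectic four-manifold $(X,\omega)$ with $b^+=b^-=2$ and $K^2=8$ that has the following properties.
\begin{enumerate}
\item There is a non-zero class $\Phi$ with $\Phi^2=0$ such that $\|u\|\ge2|u\cdot\Phi|$ for all $u\in H^2(X)$.
\item There is a closed two-form $\rho$, symplectic on a dense open set, such that every class $\alpha$ with $K\cdot\alpha>0$ contains a form $\eta$ for which $\eta+t\rho$ is symplectic and deformation equivalent to $\omega$ whenever $|t|$ is large.
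\item Every basic class of $X$ is a multiple of $K$ in $H^2(X)$.
\end{enumerate}
\end{prop}

We start from a surface isogenous to a product, of a type classified in \cite{Po}. Let $G=\langle\iota_1,\iota_2\rangle\cong(\ZZ/2)^2$. Let $T=\CC/\ZZ[i]$, with coordinate $\zeta$, and let $P=T/\pm1\cong\PP^1$. We call the four branch points of $T\to P$ the corners. The circle $\re\zeta=1/4$ maps to a simple loop $\gamma\subset P$. It cuts $P$ into discs $P_1$ and $P_2$, each containing two corners.

\smallskip
\noindent{\bf The curve $B$}: Let $P'\to P$ be the double cover branched at two general points of $P_1$, and put $B=T\times_PP'$. It has genus $3$. We let $\iota_1$ act by the covering involution of $P'$, and $\iota_2$ by $-1$ on $T$. Then $\iota_1\iota_2$ acts freely. The pull-back $\varphi_B$ of $d\zeta$ has simple zeros, and the cover $B\to P$ is trivial over $\gamma$.

\smallskip
\noindent{\bf The curve $F$}: We pick $p\in T$ with $2\operatorname{Im}p\notin\ZZ$. Let $P''\to P$ be the double cover branched at the image of $p$ and at one corner. The normalization $F_2$ of $T\times_PP''$ is a double cover of $T$ branched at $\pm p$, so it has genus $2$. The three involutions of $F_2$ over $P$ have quotients $T$, $P''$ and an elliptic curve $T_0$. We denote the first involution by $\delta$ and the last by $\delta_0$. Their product is hyperelliptic, so $\delta_0=-\delta$ on $H_1(F_2)$.

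We take a connected unramified double cover $T_1\to T_0$, with involution $\delta_1$, and put $F=F_2\times_{T_0}T_1$. It has genus $3$. The involutions $\iota_1=(1,\delta_1)$ and $\iota_2=(\delta_0,\delta_1)$ act freely on $F$, and $F/G=T_0$. The pull-back $\varphi_F$ of $d\zeta$ has simple zeros.

The monodromy of $F_2\to T$ along a horizontal circle changes when the circle crosses $p$. We choose a horizontal circle, missing $\pm p$, with trivial monodromy. We let $\ell_2\subset F_2$ be a lift, and $\ell\subset F$ a component of the preimage of $\ell_2$. The complement of $\ell_2\cup\delta\ell_2$ is a branched double cover of an annulus, hence connected. So $\ell_2+\delta_0\ell_2=\ell_2-\delta\ell_2$ is non-zero in homology. Also $\int_\ell\varphi_F\ne0$ and $\iota_2^*\varphi_F=-\varphi_F$. Therefore
\begin{equation}\label{ell}
\text{$[\ell]$ pairs non-trivially with $H^1(F)^G\cong\RR^2$,}\qquad \iota_{2*}[\ell]\ne[\ell].
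\end{equation}

\smallskip
\noindent{\bf The surgery}: The group $G$ acts freely on $B\times F$. The quotient $S$ is a minimal surface of general type with Euler number $4$, signature $0$ and $p_g=q=1$. The form $\theta=\varphi_B\wedge\varphi_F$ descends to $S$, and its zero divisor $C_0$ is a connected nodal curve. We let $\omega_0$ be a product K\"ahler form, obtained by modifying the flat area forms of $\varphi_B$ and $\varphi_F$ equivariantly near their zeros.

Over an annulus around $\gamma$, the map $S\to P$ is a product with fiber $F$. Near the torus $L=\gamma\times\ell$ we write $\varphi_B=dx_1+i\,dy_1$ and $\varphi_F=dx_2+i\,dy_2$, with $L=\{x_1=y_2=0\}$. There
$$\omega_0=dx_1\wedge dy_1+dx_2\wedge dy_2,\qquad \re\theta=dx_1\wedge dx_2-dy_1\wedge dy_2 .$$
Let $\vartheta(x_2,y_2)=(x_2+h(y_2),y_2)$ be a Dehn twist of $F$ supported near $\ell$. We define $X$ by cutting $S$ along $\gamma\times F$ and regluing by $\mathrm{id}\times\vartheta$. This is a Luttinger surgery along $L$ \cite{ADK}.

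The form $\omega_0$ is preserved by $\vartheta$, so it is defined on $X$. The form $\re\theta$ changes by $h'(y_2)\,dx_1\wedge dy_2$. On one side of the cut we add $\chi(x_1)h'(y_2)\,dx_1\wedge dy_2$, with a cut-off function $\chi$, and obtain a closed form $\rho_0$ on $X$. The added term has zero product with itself, with $\omega_0$ and with $\re\theta$. Hence
\begin{equation}\label{pair}
\omega_0\wedge\rho_0=0,\qquad \rho_0^2>0\ \text{ on }X\setminus C_0 .
\end{equation}
A neighborhood of $C_0$, with its complex structure $I$, is unaffected by the surgery.

\begin{lemm}\label{top}
The manifold $X$ has $b^+=b^-=2$ and $K^2=8$. The class $\Phi$ of a general fiber of $X\to P$ satisfies (1) of Proposition \ref{example}.
\end{lemm}

\begin{proof}
Regluing preserves the Euler number $4$ and the signature $0$. So $K^2=8$, and the claim on $b^\pm$ amounts to $b_1(X)=1$.

Let $X_i$ be the part of $X$ over $P_i$. Then $H^1(X_1)=H^1(F)^G$ and $H^1(X_2)=H^1(F)^{\iota_2}$. By the Mayer-Vietoris sequence, $H^1(X)$ consists of those $v\in H^1(F)^G$ whose image $v\pm v(\ell)\,\mathrm{PD}[\ell]$ under the twist is $\iota_2$-invariant. By \eqref{ell}, this means $v(\ell)=0$, and such $v$ form a line.

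The class $\Phi$ has positive area and square zero. The unramified double cover $(B\times F)/\langle\iota_1\iota_2\rangle$ of $S$ is an $F$-bundle over the genus two curve $\Sigma=B/\langle\iota_1\iota_2\rangle$. The regluing is fiberwise, so $X$ too has an unramified double cover that is an $F$-bundle over $\Sigma$. The transfer of $u$ has norm at most $2\|u\|$, and its image in $H_2(\Sigma)$ is $(u\cdot\Phi)[\Sigma]$. As $\|[\Sigma]\|=4$, we obtain (1).
\end{proof}

The components of $C_0$ have independent areas. In order to move area between them, we smooth the nodes.

\begin{lemm}\label{smooth}
There are closed forms $\omega$ and $\rho$, arbitrarily close to $\omega_0$ and $\rho_0$, and a smooth connected surface $C\subset X$ homologous to $C_0$, such that $\rho^2>0$ on $X\setminus C$, $\omega\wedge\rho=0$ near $C$, and $\omega+t\rho$ is symplectic for all $t\in\RR$.
\end{lemm}

\begin{proof}
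At each node we choose holomorphic coordinates with $\theta=zw\,dz\wedge dw$ on a ball of radius $4r$. Let $W$ be the union of the ball of radius $r$, thin tubes around the two axes, and the shell of points at distance greater than $3r$. Let $\chi$ be a function equal to $1$ on $[0,3r/2]$ and to $0$ on $[5r/2,\infty)$.

For small real $\mu$, we define a complex structure $I_\mu$ and an $I_\mu$-holomorphic two-form $\theta_\mu$ on $W$. On the inner ball they are $I$ and $(zw+\mu)\,dz\wedge dw$. On the shell they are $I$ and $\theta$. On the tube around $z=0$, for $|w|>r/2$, they are the pull-backs of $I$ and $\theta$ under
$$(z,w)\longmapsto\bigl(z+\mu\,\chi(|w|)/w,\ w\bigr).$$
The other tube is treated symmetrically. These definitions agree on the overlaps. The zero locus of $\theta_\mu$ smooths the node; doing this at all nodes gives $C$.

The group $H_2(W)$ is generated by two spheres, each the union of a disc in an axis and a disc in the shell. On the axis $z=0$, the form $\theta_\mu$ is zero for $|w|<r$ and equals $d\bigl(\mu^2\chi^2\,dw/2w\bigr)$ for $|w|>r/2$. By Stokes's theorem, the periods of $\theta_\mu-\theta$ are $\pm\pi i\mu^2$. They are imaginary, so $\re(\theta_\mu-\theta)=d\nu_\mu$ on $W$.

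We may take $\nu_\mu$ smooth in $\mu$ with $\nu_0=0$. Since the shell is simply connected, we may also assume that $\nu_\mu$ vanishes near the outer boundary. Next we write $\omega_0=dd^c_Iu$ on the ball, and put $\nu_\mu'=d^c_{I_\mu}u-d^c_Iu$, which vanishes on the shell. Let $\kappa$ be a function on the ball, supported in $W$ and equal to $1$ near the axes. We set
$$\rho=\rho_0+d(\kappa\nu_\mu),\qquad \omega=\omega_0+d(\kappa\nu'_\mu).$$

There is a neighborhood $U$ of $C_0$, independent of $\mu$, on which $\rho=\re\theta_\mu$ and $\omega$ is K\"ahler for $I_\mu$. On $U$ all the assertions hold by type. On the compact set $X\setminus U$ they follow from \eqref{pair}, for small $\mu$.
\end{proof}

Adding the real part of a holomorphic two-form to a K\"ahler form is a familiar way to leave the K\"ahler cone; see \cite{Dr,Li2}. We use the observation that, for a large multiple, positivity is needed only along the zero divisor.

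\begin{proof}[Proof of Proposition \ref{example}]
Let $\alpha\cdot C>0$, and put $\lambda=(\alpha\cdot C)/(\omega\cdot C)>0$. Since $C$ is connected, $\alpha$ contains a form $\eta$ equal to $\lambda\omega$ near $C$. For $0\le s\le1$, let $\eta_s=(1-s)\lambda\omega+s\eta$. Near $C$,
$$(\eta_s+t\rho)^2=\lambda^2\omega^2+t^2\rho^2>0 .$$
Away from $C$, the term $t^2\rho^2$ dominates when $|t|$ is large. So $\eta+t\rho$ is joined through symplectic forms to $\lambda\omega+t\rho$, and by Lemma \ref{smooth} to $\omega$.

Thus every class of the half-space $\alpha\cdot C>0$ is the average of two symplectic classes in the deformation class of $\omega$. Any class that is non-negative on this deformation class is then a non-negative multiple of $C$. This applies to $K$. As $C^2=C_0^2=8=K^2$, we get $K=C$ in $H^2(X)$, and (2) follows.

By (F1), it also applies to $K-e$ for a basic class $e$, which gives (3). By (F3), it applies to an exceptional class, which is impossible because $C^2>0$. Hence $X$ is minimal. The remaining assertions are in Lemma \ref{top}.
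\end{proof}

\section{Application: the symplectic cone}

Let $X$ be as in Proposition \ref{example}, and let $Z=X\#\CPb$, with exceptional class $E$. As before, $\alpha^\perp=\alpha-\frac18(K\cdot\alpha)K$ for $\alpha\in H^2(X)$.

\begin{prop}\label{obstruction}
Suppose $0<K\cdot\alpha<c$, and suppose the class $\alpha-cE$ has positive square and contains a symplectic form on $Z$. Then
\begin{equation}\label{explicit}
(c-K\cdot\alpha)\,|\alpha^\perp\cdot\Phi|\le48\,(\alpha^\perp)^2 .
\end{equation}
\end{prop}

\begin{proof}
The class $E$ has area $c>0$, so it is exceptional by (F3). Blowing down gives a symplectic manifold $(X',\omega')$ that contains a closed ball of capacity $c$. We have $H^2(X')=E^\perp=H^2(X)$ and $[\omega']=\alpha$. The two Gromov norms on this space agree, because $Z\to X$ and $Z\to X'$ induce isomorphisms on $\pi_1$.

By (F4), every basic class of $X'$ is a basic class of $X$, hence a multiple of $K$. The canonical class $K'$ of $X'$ is basic, has square $8$, and has positive area. So $K'=K$. If $X'$ had an exceptional class $e$, then $K'-2e$ would be basic by (F4), and $e$ would be a multiple of $K$. Thus $X'$ is minimal.

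We apply Theorem \ref{width} to $X'$, with the ball of capacity $c$ and seven small balls. This gives $(c-K\cdot\alpha)\|\alpha^\perp\|\le96(\alpha^\perp)^2$. Now use (1) of Proposition \ref{example}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal U\subset H^2(Z)$ be the open set of classes $\alpha-cE$ that have positive square, satisfy $0<K\cdot\alpha<c$, and violate \eqref{explicit}. By Proposition \ref{obstruction}, no class of $\mathcal U$ contains a symplectic form.

We check that $\mathcal U$ is non-empty. The space $K^\perp\subset H^2(X)$ has signature $(1,2)$, so it is spanned by null vectors. The class $\Phi$ is not a multiple of $K$. Hence there is a null vector $n\in K^\perp$ with $n\cdot\Phi=1$. For small $\epsilon>0$ we pick $u\in K^\perp$ near $n$ with $u^2=\epsilon^2$ and $u\cdot\Phi>1/2$, and put
$$\alpha=u+\epsilon^2K,\qquad c=\epsilon/2 .$$
Then $\alpha^\perp=u$, $K\cdot\alpha=8\epsilon^2$ and $\alpha^2>c^2$. The left side of \eqref{explicit} is at least $\epsilon/4-4\epsilon^2$, and the right side is $48\epsilon^2$. So $\alpha-cE\in\mathcal U$ for small $\epsilon$.

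Now let $\alpha-cE$ be any class of $\mathcal U$, and take $\eta\in\alpha$ as in (2) of Proposition \ref{example}. As $t\to\infty$, the forms $t^{-1}(\eta\pm t\rho)$ converge to $\pm\rho$, which are symplectic on an open set. By Darboux's theorem with parameters, both $\eta+t\rho$ and $\eta-t\rho$ admit a ball of capacity $c$ when $t$ is large.

Let $\Omega_\pm$ be the two blow-ups. We join them by shrinking the first ball, carrying a small ball along a deformation from $\eta+t\rho$ to $\eta-t\rho$, and expanding it to the second ball. This identifies them with deformation equivalent forms on $Z$, in the classes $\alpha\pm t[\rho]-cE$. Their average is $\alpha-cE$.
\end{proof}

\section{Further consequences}

The obstruction can be carried back to the K\"ahler surface $S$ of Section 4. Let $\tilde S$ be its blow-up at a general point. A Lagrangian torus has a preferred normal framing, and the one that $\omega_0$ gives to $L=\gamma\times\ell$ is the product framing.

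\begin{coro}\label{kahler}
Let $\Omega$ be a symplectic form on $\tilde S$ that induces the complex orientation and makes $L$ Lagrangian with the product framing. If its class $\alpha-cE$ has $0<K_S\cdot\alpha<c$, then it satisfies \eqref{explicit} with $K=K_S$.
\end{coro}

\begin{proof}
Luttinger surgery in a small neighborhood of $L$ turns $\Omega$ into a symplectic form on $Z$ of the same volume \cite{ADK}. The curve $C_0$, a general fiber and the exceptional sphere are disjoint from $L$, so their areas and intersection numbers do not change. Both sides of \eqref{explicit} are determined by these numbers and the volume.
\end{proof}

The torus $L$ has a non-zero period of $\theta$, and its class is orthogonal to $K_S$, to $\Phi$ and to itself. The space $\langle K_S,L\rangle^\perp/\langle L\rangle$ has signature $(1,2)$. So the computation of Section 5 gives classes that violate \eqref{explicit}, although they vanish on $L$, have positive square and satisfy Taubes's inequalities.

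Two questions remain. The first concerns the minimal manifold $X$ and the classes $\alpha=u+\epsilon^2K$. We have shown that either such a class is not symplectic, or every symplectic form in it has Gromov width $O(\epsilon^2)$, while the volume would allow $\epsilon$. We do not know which alternative holds.

The second is whether the torus can be dropped from Corollary \ref{kahler}. For $b^+=3$ the reduced count needs two parameters. The canonical curve supplies one, and the surgery removes the need for the other. A second parameter available for every symplectic form could extend \eqref{ineq} to K\"ahler surfaces with $p_g=1$.

\end{document}
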